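\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\pol}{\mathcal{O}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathbf{i}}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\title{Unique continuation and ergodic quantum actions on connected spaces}
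\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of A. Freslon, F. Taipe and S. Wang that a connected compact space with an ergodic action of the quantum permutation group is a point. The key step is that, for any compact quantum group, the algebraic core of an ergodic action on a connected space has no zero divisors. Neither Tannaka-Krein duality nor partitions are needed, and the argument covers the other free easy quantum groups as well. We then show with the same tools that a compact quantum group acting faithfully and ergodically on a connected compact space is classical, which answers the question of D. Goswami and H. Huang in general.
\end{abstract}

\maketitle

\section{Introduction}

A finite set with $N\geqslant 4$ points has symmetries which do not come from any group: S. Z. Wang showed in \cite{Wa98} that it is acted upon by a genuine compact quantum group, the quantum permutation group $S_{N}^{+}$. Connected spaces are much more rigid, and D. Goswami conjectured that they have no such symmetries. This is true for smooth actions on manifolds \cite{Go20}, but H. Huang obtained topological counterexamples in \cite{Hu13} by gluing $N$ copies of a space along a closed subset. Since these actions are not ergodic, he asked whether a genuine compact quantum group can act faithfully and ergodically on a connected compact space.

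For quantum permutations, the answer is the rigidity theorem which concludes the work \cite{FTW21} of A. Freslon, F. Taipe and S. Wang: \emph{if $S_{N}^{+}$, $N\geqslant 4$, acts ergodically on a connected compact space $X$, then $X$ is a point} \cite[Thm 6.5]{FTW21}. Their proof reads the product of $C(X)$ on the spectral functor of the action, by Tannaka-Krein reconstruction. Commutativity then forces certain subrepresentations of tensor squares to consist of symmetric or of antisymmetric tensors. This is ruled out by explicit vectors, built from the description of these subrepresentations by non-crossing partitions \cite{FW16}. Variants of that construction handle six other families of easy quantum groups \cite[Thm 6.7]{FTW21}. The same authors later classified the actions on possibly disconnected spaces in \cite{FTW23}, starting from these computations. We do not know of another proof.

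Our aim is to prove the rigidity theorem without any of this machinery. A finite-dimensional invariant space of functions maps $X$ to a Euclidean sphere. Ergodicity implies that the dimension of the linear span of a ball depends on its radius but not on its centre, and connectedness then implies that every ball spans the whole space. Consequently, the algebraic core of the action is an integral domain. Since a commutative domain can only be graded by commuting elements, while $S_{N}^{+}$ contains the dual of $\Z_{2}\ast\Z_{2}$, the theorem follows. The only input from the representation theory of $S_{N}^{+}$ is one inclusion in the fusion rules.

The last step is not new. It is the argument by which T. Banica, J. Bhowmick and K. De Commer, following F. Boca \cite{Bo95}, excluded isometric actions on connected Riemannian manifolds in \cite[Sec 3]{BBD12}. There, the absence of zero divisors comes from the theory of Laplace eigenfunctions, and our contribution is to derive it from ergodicity alone. For this we use integral operators whose kernel is a function of a distance. The equivariance of such an operator was used for isometric actions by A. Chirvasitu and D. Goswami in \cite[Sec 5]{CG20}, and the link between orthogonal and isometric actions on subsets of $\R^{n}$ comes from \cite{Go15}. We prove what we need directly.

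The paper is organized as follows. Section \ref{sec:preliminaries} collects standard facts. Section \ref{sec:continuation} shows that the algebraic core is a domain, and Section \ref{sec:permutations} deduces the rigidity theorem, first for $S_{N}^{+}$ and then for all the other quantum groups of \cite[Thm 6.7]{FTW21}. Section \ref{sec:general}, which is not needed for these results, answers H. Huang's question negatively for every compact quantum group. To our knowledge, that case was open.

\subsection*{Conventions}
Compact spaces are Hausdorff and non-empty. We write $\langle\cdot,\cdot\rangle$ and $\vert\cdot\vert$ for the Euclidean inner product and norm of $\R^{n}$, and $t_{+} = \max(t, 0)$.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Compact quantum groups}

Our reference for the general theory is \cite{NT13}. For a compact quantum group $\G = (C(\G), \Delta)$, we denote by $\pol(\G)$ the dense Hopf $*$-algebra of coefficients of finite-dimensional representations, by $\varepsilon$ its counit and by $h$ the Haar state, which is faithful on $\pol(\G)$. The tensor product $v\boxtimes w$ of two representations has coefficients $v_{ij}w_{kl}$.

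The algebra $\pol(S_{N}^{+})$ is the universal unital $*$-algebra generated by the entries of an $N\times N$ matrix $p = (p_{ij})$ of projections whose rows and columns add up to $1$, with $\Delta(p_{ij}) = \sum_{k}p_{ik}\otimes p_{kj}$. By a theorem of T. Banica \cite{Ba99}, for $N\geqslant 4$ its irreducible representations form a sequence $(u^{k})_{k\geqslant 0}$ such that $u^{0}$ is trivial, $p\cong u^{0}\oplus u^{1}$ and $u^{k}\boxtimes u^{l}\cong\bigoplus_{\vert k-l\vert\leqslant m\leqslant k+l}u^{m}$. All we retain from this is that
\begin{equation}\label{eq:fusion}
p\subset u^{k}\boxtimes u^{k}\quad\text{for every } k\geqslant 1.
\end{equation}

\subsection{Ergodic actions on classical spaces}

An \emph{action} of $\G$ on a compact space $X$ is a unital $*$-homomorphism $\alpha : C(X)\to C(X)\otimes C(\G)$ such that $(\alpha\otimes\id)\alpha = (\id\otimes\Delta)\alpha$ and $(1\otimes C(\G))\alpha(C(X))$ has dense span. Evaluating the first leg at $x\in X$ gives a unital $*$-homomorphism
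\begin{equation*}
\alpha_{x} : C(X)\to C(\G).
\end{equation*}
A function $g$ is \emph{fixed} if $\alpha_{x}(g) = g(x)1$ for all $x$, and the action is \emph{ergodic} if fixed functions are constant. \emph{Throughout the paper, $\alpha$ is an ergodic action of $\G$ on $X$.}

By a theorem of P. Podle\'s \cite[Thm 1.5]{Po95}, there is a dense unital $*$-subalgebra $\BB\subset C(X)$, the \emph{algebraic core}, on which $\alpha$ is a coaction of the Hopf algebra $\pol(\G)$. In particular $\varepsilon(\alpha_{x}(b)) = b(x)$ for $b\in\BB$. The core is a sum of finite-dimensional invariant subspaces, each having a basis $(b_{i})$ such that $\alpha(b_{j}) = \sum_{i}b_{i}\otimes w_{ij}$ for an irreducible representation $w$. We then say that $w$ \emph{occurs} in $\BB$.

Let $\AAA\subset\pol(\G)$ be the algebra generated by the elements $\alpha_{x}(b)$ for $x\in X$ and $b\in\BB$. It contains the coefficients of any $w$ occurring in $\BB$, because $\alpha_{x}(b_{j}) = \sum_{i}b_{i}(x)w_{ij}$ and the vectors $(b_{i}(x))_{i}$ span the whole space when the $b_{i}$ are linearly independent. The action is \emph{faithful} if $\AAA = \pol(\G)$; see \cite[Sec 3.1]{Hu16} for equivalent definitions.

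For $g\in C(X)$, the function $(\id\otimes h)\alpha(g)$ is fixed by invariance of $h$, hence is a constant $\mu(g)$. This defines a Radon probability measure $\mu$ on $X$, and invariance of $h$ also gives
\begin{equation}\label{eq:invariance}
\int_{X}\alpha_{y}(g)\,d\mu(y) = \mu(g)1.
\end{equation}
Moreover, $\mu$ is faithful on $\BB$. Indeed, if $b\in\BB$ and $\mu(b^{*}b) = 0$, then $h(\alpha_{x}(b)^{*}\alpha_{x}(b)) = 0$ for all $x$, so that $\alpha_{x}(b) = 0$ and $b(x) = \varepsilon(\alpha_{x}(b)) = 0$.

\begin{defi}
A \emph{frame} is a tuple $f = (f_{1}, \dots, f_{n})$ of real-valued functions in $\BB$ which is orthonormal in $L^{2}(\mu)$ and spans an invariant subspace. We regard it as a map $f : X\to\R^{n}$, and we define a matrix $v\in M_{n}(\pol(\G))$ by $\alpha(f_{j}) = \sum_{i}f_{i}\otimes v_{ij}$.
\end{defi}

\begin{lem}\label{lem:frame}
Every finite subset of $\BB$ lies in the complex span of a frame. For any frame, the entries of $v$ are self-adjoint, $v^{t}v = vv^{t} = 1$, and for all $x, y\in X$ we have $\vert f(x)\vert^{2} = n$ and
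\begin{equation}\label{eq:orthogonality}
\sum_{j}\alpha_{x}(f_{j})\alpha_{y}(f_{j}) = \langle f(x), f(y)\rangle 1.
\end{equation}
\end{lem}

\begin{proof}
A finite subset of $\BB$ lies in a finite-dimensional invariant subspace $V$, and an orthonormal basis of the real-valued functions in $V + V^{*}$ is a frame. For any frame, $v_{ij}^{*} = v_{ij}$ because the $f_{i}$ are real. Applying \eqref{eq:invariance} to $f_{j}f_{l}$ gives $v^{t}v = 1$, and since the representation $v$ is invertible, $vv^{t} = 1$ as well. The left-hand side of \eqref{eq:orthogonality} is $\sum_{i,k}f_{i}(x)f_{k}(y)(vv^{t})_{ik}$, whence the formula. Taking $y = x$ shows that $\vert f\vert^{2}$ is fixed, so it equals its integral $n$.
\end{proof}

\section{Unique continuation}\label{sec:continuation}

Let us fix a frame $f$ and consider the continuous pseudo-metric $d(x, y) = \vert f(x) - f(y)\vert$ on $X$. For $r > 0$, we average over balls of radius $r$ by means of the operator $K_{r} : C(X)\to C(X)$ given by
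\begin{equation*}
K_{r}(g)(x) = \int_{X}\phi_{r}(x, y)g(y)\,d\mu(y),\qquad \phi_{r}(x, y) = \left(r^{2} - d(x, y)^{2}\right)_{+}.
\end{equation*}
We first check that it commutes with the action.

\begin{lem}\label{lem:equivariance}
For all $g\in C(X)$ and $x\in X$,
\begin{equation*}
\alpha_{x}(K_{r}(g)) = \int_{X}\phi_{r}(x, y)\alpha_{y}(g)\,d\mu(y).
\end{equation*}
\end{lem}

\begin{proof}
Both sides depend linearly and continuously on the kernel, for the uniform norm. Since $d(x, y)^{2} = 2n - 2\langle f(x), f(y)\rangle$, the Weierstrass approximation theorem allows us to replace $\phi_{r}$ by
\begin{equation*}
\langle f(x), f(y)\rangle^{m} = \sum_{\ii}f_{\ii}(x)f_{\ii}(y),\quad\text{where } f_{\ii} = f_{i_{1}}\cdots f_{i_{m}} \text{ for } \ii\in\{1, \dots, n\}^{m}.
\end{equation*}
The corresponding operator is $K(g) = \sum_{\ii}\mu(f_{\ii}g)f_{\ii}$, and \eqref{eq:invariance} gives
\begin{equation*}
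\alpha_{x}(K(g)) = \int_{X}\Big(\sum_{\ii}\alpha_{x}(f_{\ii})\alpha_{y}(f_{\ii})\Big)\alpha_{y}(g)\,d\mu(y).
\end{equation*}
Because $C(X)$ is commutative, the sum in parentheses can be written as
\begin{equation*}
\sum_{\ii}\alpha_{x}(f_{i_{1}})\cdots\alpha_{x}(f_{i_{m}})\,\alpha_{y}(f_{i_{m}})\cdots\alpha_{y}(f_{i_{1}}).
\end{equation*}
Summing over $i_{m}, \dots, i_{1}$ in turn with \eqref{eq:orthogonality}, we find $\langle f(x), f(y)\rangle^{m}1$, as required.
\end{proof}

The next statement is the heart of the paper. It concerns the subspaces
\begin{equation*}
E_{r}(x) = \spa_{\R}\{f(y) \mid y\in\supp\mu,\ d(x, y) < r\}\subset\R^{n}.
\end{equation*}

\begin{propo}\label{prop:span}
If $X$ is connected, then $E_{r}(x) = \R^{n}$ for all $x\in X$ and $r > 0$.
\end{propo}

\begin{proof}
We start by showing that $\dim E_{r}(x)$ does not depend on $x$. Let $T\in M_{n}(C(X))$ be the real symmetric matrix with entries $T_{ij} = K_{r}(f_{i}f_{j})$. For $c\in\R^{n}$,
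\begin{equation*}
\langle T(x)c, c\rangle = \int_{X}\phi_{r}(x, y)\langle f(y), c\rangle^{2}\,d\mu(y),
\end{equation*}
so $T(x)$ is positive with kernel $E_{r}(x)^{\perp}$, and its rank is $\dim E_{r}(x)$. Applying $\alpha_{x}$ entrywise, Lemma \ref{lem:equivariance} gives $\alpha_{x}(T) = v^{t}T(x)v$. As $vv^{t} = 1$, we get $\alpha_{x}(T^{m}) = v^{t}T(x)^{m}v$ for all $m\geqslant 1$, and
\begin{equation*}
\alpha_{x}(\Tr(T^{m})) = \sum_{i, k}(T(x)^{m})_{ik}\sum_{j}v_{ij}v_{kj} = \Tr(T(x)^{m})1.
\end{equation*}
By ergodicity, all the functions $\Tr(T^{m})$ are constant. They determine the eigenvalues of $T(x)$ with their multiplicities, so $\dim E_{r}(x)$ is a number $D(r)$ independent of $x$.

The function $D$ is non-decreasing and takes values in $\{0, \dots, n\}$, hence it is constant on some interval $(0, 2r_{0}]$. It is enough to treat $r\leqslant r_{0}$. If $d(x, y) < r$, then $E_{r}(x)$ and $E_{r}(y)$ are both contained in $E_{2r}(x)$ and have the same dimension as it, so they are equal. Thus $x\mapsto E_{r}(x)$ is locally constant, and by connectedness it takes a single value $E$. This subspace contains $f(y)$ for every $y\in\supp\mu$. Any $c\in E^{\perp}$ therefore satisfies $\vert c\vert^{2} = \int_{X}\langle f(y), c\rangle^{2}\,d\mu(y) = 0$, so that $E = \R^{n}$.
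\end{proof}

\begin{coro}\label{cor:domain}
If $X$ is connected, then $\BB$ is an integral domain.
\end{coro}

\begin{proof}
Let $a, b\in\BB$ with $ab = 0$ and $a(x)\neq 0$ for some $x$. Choose a frame $f$ whose span contains $a$ and $b$, so that $a(y)$ and $b(y)$ are linear functions of $f(y)$. Then $a$ has no zero on some ball $\{y \mid d(x, y) < r\}$, hence $b$ vanishes on that ball. By Proposition \ref{prop:span}, $b = 0$.
\end{proof}

\section{Rigidity for free easy quantum groups}\label{sec:permutations}

\subsection{Quantum permutations}

We now restrict the action to duals of discrete groups. The following is the computation of \cite[Prop 3.1]{BBD12}, with Corollary \ref{cor:domain} in place of Riemannian geometry.

\begin{lem}\label{lem:groupdual}
Assume that $X$ is connected. If $\Gamma$ is a group and $\pi : \pol(\G)\to\C[\Gamma]$ is a morphism of Hopf algebras, then $\pi(\AAA)$ is commutative.
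\end{lem}

\begin{proof}
The map $\beta = (\id\otimes\pi)\alpha$ is a coaction of $\C[\Gamma]$ on $\BB$, that is to say a grading: $\BB$ is spanned by elements $a$ such that $\beta(a) = a\otimes\gamma$ for some $\gamma\in\Gamma$. If $a$ and $a'$ are non-zero, of degrees $\gamma$ and $\gamma'$, then
\begin{equation*}
aa'\otimes\gamma\gamma' = \beta(aa') = \beta(a'a) = aa'\otimes\gamma'\gamma.
\end{equation*}
Since $aa'\neq 0$ by Corollary \ref{cor:domain}, $\gamma$ and $\gamma'$ commute. To conclude, note that $\pi(\AAA)$ is generated by the elements $\pi(\alpha_{x}(a)) = a(x)\gamma$.
\end{proof}

This is all that is needed for the rigidity theorem.

\begin{theo}[{\cite[Thm 6.5]{FTW21}}]\label{thm:main}
Let $N\geqslant 4$. A connected compact space $X$ on which $S_{N}^{+}$ acts ergodically is reduced to a point.
\end{theo}

\begin{proof}
Suppose that $X$ has at least two points. Then $\BB$ contains a non-constant function, so by ergodicity some $u^{k}$ with $k\geqslant 1$ occurs in $\BB$. The algebra $\AAA$ contains the coefficients of $u^{k}$, hence those of $u^{k}\boxtimes u^{k}$, hence all the $p_{ij}$ by \eqref{eq:fusion}.

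Let $s, t$ be the generators of $\Gamma = \Z_{2}\ast\Z_{2}$ and consider the projections $e = (1+s)/2$ and $e' = (1+t)/2$. The assignment
\begin{equation}\label{eq:dihedral}
p\mapsto
\begin{pmatrix} e & 1-e \\ 1-e & e\end{pmatrix}\oplus
\begin{pmatrix} e' & 1-e' \\ 1-e' & e'\end{pmatrix}\oplus I_{N-4}
\end{equation}
respects the defining relations and the coproduct, so it defines a morphism of Hopf algebras $\pi : \pol(S_{N}^{+})\to\C[\Gamma]$. The elements $\pi(p_{11}) = e$ and $\pi(p_{33}) = e'$ of $\pi(\AAA)$ do not commute, which contradicts Lemma \ref{lem:groupdual}.
\end{proof}

\begin{rem}
Corollary \ref{cor:domain} explains the role of ergodicity. In the examples of \cite{Hu13}, two functions supported on different copies of the glued space have zero product, and this is what leaves room for a grading by non-commuting elements.
\end{rem}

\subsection{The other families}

The same reasoning applies to the remaining quantum groups of \cite{FTW21}, once their fusion rules are recalled.

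\begin{theo}[{\cite[Thm 6.7]{FTW21}}]\label{thm:easy}
The conclusion of Theorem \ref{thm:main} holds for $O_{N}^{+}$ with $N\geqslant 3$, and for $B_{N}^{+}$, $B_{N}^{\prime +}$, $B_{N}^{\sharp +}$, $S_{N}^{\prime +}$ and $H_{N}^{+}$ with $N\geqslant 4$.
\end{theo}

\begin{proof}
Call a representation \emph{non-abelian} if two of its coefficients have non-commuting images under some Hopf algebra morphism to a group algebra. By \eqref{eq:fusion} and \eqref{eq:dihedral}, $u^{k}\boxtimes u^{k}$ is non-abelian for $k\geqslant 1$. If $\rho$ occurs in $\BB$, then so does $\bar{\rho}$, hence $\rho\boxtimes\bar{\rho}$ cannot be non-abelian by Lemma \ref{lem:groupdual}. We check below that this only leaves one-dimensional representations $\rho$ with $\rho^{2} = 1$. Then $\BB$ is spanned by functions $b$ such that $b^{2}$ is fixed. Such a function takes at most two values, so it is constant and $X$ is a point.
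\begin{enumerate}
\item The irreducible representations of $O_{N}^{+}$ form a sequence $(w^{k})_{k\geqslant 0}$ with $w^{0}$ trivial, $w = w^{1}$ fundamental and $w^{k}\boxtimes w^{k}\cong w^{0}\oplus w^{2}\oplus\cdots\oplus w^{2k}$ \cite{Ba96}. They are self-conjugate, and $w^{k}\boxtimes w^{k}$ contains $w\boxtimes w$ for $k\geqslant 1$. The latter is non-abelian: the morphism $w_{ij}\mapsto\delta_{ij}s_{i}$ to $\C[\Z_{2}^{\ast N}]$ sends $w_{11}w_{22}$ and $w_{22}w_{33}$ to $s_{1}s_{2}$ and $s_{2}s_{3}$. This also settles $B_{N}^{+}\cong O_{N-1}^{+}$ \cite{Ra12}.

\item By \cite{Ra12, We13}, the Hopf algebras of $B_{N}^{\prime +}$, $B_{N}^{\sharp +}$ and $S_{N}^{\prime +}$ are respectively
\begin{equation*}
\pol(O_{N-1}^{+})\otimes\C[\Z_{2}],\qquad \pol(O_{N-1}^{+})\ast\C[\Z_{2}],\qquad \pol(S_{N}^{+})\otimes\C[\Z_{2}].
\end{equation*}
Let $z$ be the generator of $\Z_{2}$. By \cite{Wa95a, Wa95b}, an irreducible representation other than $1$ and $z$ has the form $\rho = z^{\epsilon}\boxtimes\sigma\boxtimes\rho'$, where $\epsilon\in\{0, 1\}$, $\sigma$ is a non-trivial irreducible representation of the first factor and $\rho'$ is some representation. Then $\rho\boxtimes\bar{\rho}$ contains $z^{\epsilon}\boxtimes\sigma\boxtimes\bar{\sigma}\boxtimes z^{\epsilon}$. Sending $z$ to $1$ maps this to $\sigma\boxtimes\bar{\sigma}$, which we know to be non-abelian.

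\item By \cite{BV09}, the irreducible representations $\rho_{\omega}$ of $H_{N}^{+}$ are indexed by the words $\omega$ over $\Z_{2}$. The empty word gives the trivial one, conjugation is the reversal $\omega\mapsto\bar{\omega}$, and for letters $i, j$ the product $\rho_{i\omega}\boxtimes\rho_{\bar{\omega}j}$ contains $\rho_{i+j}$. Taking $j = i$, we see that $\rho\boxtimes\bar{\rho}$ contains $1\oplus\rho_{0}$ whenever $\rho$ is non-trivial. Moreover $1\oplus\rho_{0}\cong(q_{ij}^{2})$, where $q$ is the fundamental representation. The morphism $q_{ij}\mapsto p_{ij}$ to $\pol(S_{N}^{+})$ maps $(q_{ij}^{2})$ to $p$, which is non-abelian by \eqref{eq:dihedral}. \qedhere
\end{enumerate}
\end{proof}

\section{Arbitrary compact quantum groups}\label{sec:general}

There are genuine compact quantum groups in which all group dual subgroups are classical \cite[Sec 3]{BBD12}, and Lemma \ref{lem:groupdual} says nothing about those. To reach them, we combine Proposition \ref{prop:span} with a second consequence of Lemma \ref{lem:equivariance}. It expresses that the action does not separate nearby points, and is close to the properties of isometric actions used by A. Chirvasitu in \cite{Ch16}. We keep the notations of Section \ref{sec:continuation}.

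\begin{lem}\label{lem:locality}
Let $r > 0$ and let $g, g'\in C(X)$ be such that $d(z, z')\geqslant r$ whenever $g(z)g'(z')\neq 0$. If $x\in X$, $y\in\supp\mu$ and $d(x, y) < r$, then
\begin{equation*}
\alpha_{x}(g)\alpha_{y}(g') = \alpha_{y}(g')\alpha_{x}(g) = 0.
\end{equation*}
\end{lem}

\begin{proof}
Splitting real and imaginary parts into positive and negative parts, we may assume that $g, g'\geqslant 0$. The hypothesis gives $gK_{r}(g')g = 0$, so by Lemma \ref{lem:equivariance},
\begin{equation*}
\int_{X}\phi_{r}(x, y)\,\alpha_{x}(g)\alpha_{y}(g')\alpha_{x}(g)\,d\mu(y) = 0.
\end{equation*}
The integrand is positive and continuous in $y$, hence it vanishes on $\supp\mu$. For $y$ as in the statement, this means that $\alpha_{y}(g')^{1/2}\alpha_{x}(g) = 0$. Thus $\alpha_{y}(g')\alpha_{x}(g) = 0$, and taking adjoints gives the other equality.
\end{proof}

\begin{theo}\label{thm:general}
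For any ergodic action of a compact quantum group $\G$ on a connected compact space $X$, the algebra $\AAA$ is commutative. In particular, if the action is faithful, then $\G$ is a classical compact group.
\end{theo}

\begin{proof}
By Lemma \ref{lem:frame}, it suffices to show that the entries of the matrix $v$ of any frame $f$ commute with one another. Fix $x\in X$ and an index $l$, and set $a = \alpha_{x}(f_{l})$. We claim that for all real numbers $s < t$ and all $i, j$,
\begin{equation}\label{eq:gap}
(s - a)_{+}\,v_{ij}\,(a - t)_{+} = 0.
\end{equation}
Set $r = (t - s)/3$ and let $\chi : \R\to[0, 1]$ be continuous, equal to $0$ on $(-\infty, s + r]$ and to $1$ on $[s + 2r, \infty)$. Write $f_{j} = g_{1} + g_{2}$ with $g_{1} = \chi(f_{l})f_{j}$. Because $\vert f_{l}(z) - f_{l}(z')\vert\leqslant d(z, z')$, Lemma \ref{lem:locality} applies to the pair $((s - f_{l})_{+}, g_{1})$ and to the pair $((f_{l} - t)_{+}, g_{2})$. For $y\in\supp\mu$ with $d(x, y) < r$, it gives $(s - a)_{+}\alpha_{y}(g_{1}) = 0$ and $\alpha_{y}(g_{2})(a - t)_{+} = 0$, so that
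\begin{equation*}
\sum_{i}f_{i}(y)\,(s - a)_{+}\,v_{ij}\,(a - t)_{+} = (s - a)_{+}\,\alpha_{y}(f_{j})\,(a - t)_{+} = 0.
\end{equation*}
These vectors $f(y)$ span $\R^{n}$ by Proposition \ref{prop:span}, which proves \eqref{eq:gap}.

Now represent $C(\G)$ faithfully on a Hilbert space. Passing to support projections in \eqref{eq:gap} yields $1_{(-\infty, s)}(a)\,v_{ij}\,1_{(t, \infty)}(a) = 0$. Given $\lambda\in\R$, let $s$ and $t$ decrease to $\lambda$ with $\lambda < s < t$. In the strong limit we get $Pv_{ij}(1 - P) = 0$, where $P = 1_{(-\infty, \lambda]}(a)$. Being self-adjoint, $v_{ij}$ therefore commutes with $P$. As $\lambda$ is arbitrary, it commutes with $a = \sum_{k}f_{k}(x)v_{kl}$. This holds for every $x$, and the vectors $f(x)$ span $\R^{n}$, so $v_{ij}$ commutes with every $v_{kl}$.
\end{proof}

\begin{rem}
Theorem \ref{thm:general} is a negative answer to \cite[Question 3.12]{Hu13}. In contrast with \cite{Go20}, it assumes no smoothness of the space or of the action. Ergodicity cannot be dropped, by the examples of \cite{Hu13}, and neither can connectedness, as the action of $S_{N}^{+}$ on $N$ points shows.
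\end{rem}

\end{document}
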